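\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Hh}{\mathcal H}

\begin{document}
\title[Bottom spectrum and total scalar curvature]{Bottom spectrum and total scalar curvature of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every K\"ahler metric on a non-uniruled projective manifold, we bound the bottom spectrum of the universal cover by the average scalar curvature. The bound is sharp, it depends only on the K\"ahler class, and its equality case characterizes complex hyperbolic manifolds. We also prove an integral gradient estimate for positive harmonic functions with the complex hyperbolic constant, and sharp spectral estimates for several classes of complete K\"ahler manifolds with scalar curvature bounded below.
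\end{abstract}
\maketitle

\section{Introduction}

Our subject is the relation between the curvature of a complete manifold $M$, its positive harmonic functions, and the bottom of its spectrum
\[
\lambda_1(M)=\inf_{\chi\in C_0^\infty(M)}\frac{\int_M|\nabla\chi|^2}{\int_M\chi^2}.
\]
If $M$ has dimension $n$ and $\mathrm{Ric}\ge-(n-1)$, then $\lambda_1(M)\le (n-1)^2/4$ by Cheng's theorem \cite{C}, and $|\nabla\ln u|$ is uniformly bounded for positive harmonic $u$ by Yau's estimate \cite{Y}.

For K\"ahler manifolds of complex dimension $m$ the model is $\mathbb{CH}^m$, which has $\mathrm{Ric}=-2(m+1)$, scalar curvature $S=-4m(m+1)$ and $\lambda_1=m^2$. P.~Li and J.~Wang \cite{LW} proved
\begin{equation}\label{m2}
\lambda_1(M)\le m^2
\end{equation}
under a lower bound on the bisectional curvature. Munteanu \cite{M1} showed that $\mathrm{Ric}\ge-2(m+1)$ is enough. His tool was the case $p=2$ of the estimate
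\begin{equation}\label{MW}
\int_Mu|\nabla\ln u|^p\chi^2\le\big((2m)^p+\epsilon\big)\int_Mu\chi^2+C\int_Mu|\nabla\chi|^2
\end{equation}
for positive harmonic $u$, which Munteanu and L.~Wang \cite{MW} extended to $p\le 2m+4$. Under the same Ricci bound, the universal cover of a compact manifold attains (\ref{m2}) only if it is $\mathbb{CH}^m$ \cite{M2}. These proofs rest on the Bochner formula and use the Ricci bound at every point.

Later work asks how much of the theory survives when only the scalar curvature is controlled. Under various topological assumptions one has
\[
\lambda_1(M)\le-\frac{n-1}{4n}\inf S .
\]
This is due to Davaux \cite{Da}, following Ono \cite{On}, to Munteanu and J.~Wang \cite{MJ} in dimension three, and in further generality and with rigidity to Wang and Zhu \cite{WZ1,WZ2} and Bei and Cecchini \cite{BeC}. Related K\"ahler results are in \cite{BDT}. The model here is real hyperbolic space. For a K\"ahler manifold with $S\ge-4m(m+1)$ the inequality gives $m^2+\frac{m-1}2$ rather than $m^2$.

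We show that on universal covers the sharp K\"ahler estimate needs no pointwise curvature assumption at all. Let $(X,g)$ be a compact connected K\"ahler manifold with K\"ahler form $\omega$ and universal cover $M$. Its average scalar curvature
\[
\overline S=\frac1{\mathrm{Vol}(X)}\int_XS=-4\pi m\,\frac{c_1(K_X)\cdot[\omega]^{m-1}}{[\omega]^m}
\]
depends only on the K\"ahler class. We call $X$ \emph{admissible} if
\begin{enumerate}
\item[(i)] the canonical bundle $K_X$ is pseudoeffective, and
\item[(ii)] some K\"ahler form on $X$ lifts to the curvature form of a Hermitian holomorphic line bundle on $M$.
\end{enumerate}
Neither condition involves $g$. Every non-uniruled projective manifold is admissible by \cite{BDPP}. So is every compact aspherical K\"ahler manifold: (i) follows from \cite{Ou}, and (ii) holds because $\omega$ is exact on $M$.

\begin{theorem}\label{A}
Let $X$ be admissible, of complex dimension $m$. For every K\"ahler metric $g$ on $X$, the universal cover satisfies
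\begin{equation}\label{main}
\lambda_1(M)\le-\frac{m}{4(m+1)}\,\overline S=\frac{\pi m^2}{m+1}\,\frac{c_1(K_X)\cdot[\omega]^{m-1}}{[\omega]^m}.
\end{equation}
If $\overline S\neq0$, equality holds if and only if $M$ is holomorphically isometric to $\mathbb{CH}^m$, up to scaling.
\end{theorem}

Thus, for these manifolds, the estimate of \cite{M1} and the rigidity theorem of \cite{M2} hold with the Ricci bound replaced by the single numerical condition $\overline S\ge-4m(m+1)$. For $m=1$ the inequality can be deduced from uniformization, cf.\ \cite{Le}. Condition (i) cannot be dropped, because the product of a hyperbolic surface and a small round sphere has $S>0$ and $\lambda_1(M)>0$. We do not know whether (ii) can be dropped.

The gradient estimate (\ref{MW}) for $p=2$ extends in the same way.

\begin{theorem}\label{B}
Let $(X,g)$ be as in Theorem \ref{A}. For each $\epsilon>0$ there is $C=C(X,g,\epsilon)$ such that
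\[
\int_Mu|\nabla\ln u|^2\chi^2\le\Big(-\frac m{m+1}\overline S+\epsilon\Big)\int_Mu\chi^2+C\int_Mu|\nabla\chi|^2
\]
for all positive harmonic functions $u$ on $M$ and all $\chi\in C_0^\infty(M)$.
\end{theorem}

When $\overline S=-4m(m+1)$ the constant is $4m^2+\epsilon$. In this generality (\ref{MW}) fails for every $p>2$, already when $m=1$; see the end of Section \ref{S4}.

The method also applies without a compact quotient.

\begin{theorem}\label{C}
Let $(M,g)$ be a complete K\"ahler manifold of complex dimension $m$ with $S\ge-4m(m+1)$. Then $\lambda_1(M)\le m^2$ in each of the following cases:
\begin{enumerate}
\item[(a)] $M$ is K\"ahler hyperbolic \cite{G}, that is, $\omega=d\eta$ with $\eta$ bounded;
\item[(b)] $M$ is a bounded domain in $\mathbb C^m$ and $\omega$ is exact;
\item[(c)] $M$ is simply connected and has nonpositive sectional curvature.
\end{enumerate}
\end{theorem}

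All three classes contain $\mathbb{CH}^m$, so the bound is sharp in each.

Our test functions come from holomorphic forms. If $\sigma$ is a nonzero holomorphic $m$-form, then $\Delta\ln|\sigma|^2\ge S$, and integrability of $|\sigma|^{2a}$ gives $4\lambda_1\le-a\inf S$. The $L^2$ theory corresponds to $a=1$, whereas the sharp constant requires $a=\frac m{m+1}$. The main new step is Theorem \ref{Lp}: on any complete K\"ahler manifold, a dense set of positively twisted $L^2$ holomorphic $m$-forms is integrable for all $a\in(\frac m{m+1},1]$. We prove this by showing that the $L^2$ mass of such a form is roughly $\tau^{-1}$ outside a set of volume $O(\tau^m)$. On universal covers we then remove the twist by an induction on pluricanonical forms, modeled on the work of Siu \cite{S} and P\u aun \cite{P} on plurigenera.

Section \ref{S2} contains the integrability theorem and Section \ref{S3} the induction. Section \ref{S4} proves (\ref{main}) and Theorems \ref{B} and \ref{C}. The equality case is settled in Section \ref{S5}.

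\section{An integrability estimate for holomorphic forms}\label{S2}

In this section $(M,g)$ is any connected complete K\"ahler manifold, with K\"ahler form $\omega$ and Ricci form $\rho$. We normalize $\mathrm{tr}\,\omega=m$, so that
\[
S=2\,\mathrm{tr}\,\rho,\qquad \Delta f=2\,\mathrm{tr}(\ddb f).
\]
The canonical bundle $K$ carries the induced metric, of curvature $-\rho$. A function $\phi\not\equiv-\infty$ is quasi-psh if it is locally the sum of a smooth and a plurisubharmonic function. It is $\alpha$-psh if moreover $\alpha+\ddb\phi\ge0$.

A singular metric on a holomorphic line bundle $L$ will mean $h=h_0e^{-\phi}$, with $h_0$ smooth and $\phi$ quasi-psh. Its curvature is $\Theta(h)=\Theta(h_0)+\ddb\phi$. Let $\Hh(h)$ be the Hilbert space of holomorphic sections $\sigma$ of $K\otimes L$ with $\|\sigma\|^2=\int_M|\sigma|_h^2<\infty$. Norm convergence in $\Hh(h)$ implies locally uniform convergence.

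Fix a holomorphic line bundle $A$ with a smooth metric $h_A$ whose curvature satisfies $\omega_A\ge c_A\omega$, where $c_A>0$ is a constant.

\begin{theorem}\label{Lp}
Let $h$ be a singular metric on $L$ with $\Theta(h)\ge\epsilon\,\omega_A$ for some $\epsilon>0$. Then the sections $\sigma\in\Hh(h)$ such that
\[
\int_M|\sigma|_h^{2a}<\infty\qquad\text{for all }a\in\Big(\frac m{m+1},1\Big]
\]
are dense in $\Hh(h)$.
\end{theorem}

For a $(0,1)$-form $\xi$ and a positive definite $(1,1)$-form $\Omega$, let $|\xi|_\Omega^2$ be the least $t$ with $i\bar\xi\wedge\xi\le t\,\Omega$. We use H\"ormander's estimate in the following form \cite[Th\'eor\`eme 5.1]{D1}.

\begin{theorem}[Demailly]\label{Dem}
Suppose that $\Theta(h)\ge\Omega$, where $\Omega$ has locally integrable coefficients and is positive definite almost everywhere. Let $\xi$ be a $\bar\partial$-closed $(0,1)$-form with values in $K\otimes L$ and $L^2_{loc}$ coefficients, such that $\int_M|\xi|^2_{\Omega,h}<\infty$. Then $\bar\partial v=\xi$ has a solution with $\int_M|v|_h^2\le\int_M|\xi|_{\Omega,h}^2$.
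\end{theorem}

The first lemma is the weighted estimate for the Bergman projection of Berndtsson and Charpentier \cite{BC}, which goes back to Donnelly and Fefferman \cite{DF}. We include their argument.

\begin{lemma}\label{proj}
Let $\psi$ be a bounded quasi-psh function such that
\[
\Theta(h)+\ddb\psi\ge\Omega:=\kappa^{-1}i\partial\psi\wedge\bar\partial\psi+c\,\omega
\]
for constants $0<\kappa<1$ and $c>0$. Let $\sigma_0\in\Hh(h)$ and $\chi\in C_0^\infty(M)$, and let $\sigma$ be the orthogonal projection of $\chi\sigma_0$ onto $\Hh(h)$. Then
\[
\int_M|\chi\sigma_0-\sigma|_h^2e^\psi\le\frac1{c(1-\sqrt\kappa)^2}\int_M|\bar\partial\chi|_\omega^2|\sigma_0|_h^2e^\psi .
\]
\end{lemma}

\begin{proof}
Put $v=\chi\sigma_0-\sigma$. Since $\psi$ is bounded, it lies in $W^{1,2}_{loc}$, and $\Hh(he^{-\psi})=\Hh(h)$ as sets. The section $e^\psi v$ is orthogonal to this space in $L^2(he^{-\psi})$. It is therefore the solution of least norm of its own $\bar\partial$-equation
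\[
\bar\partial(e^\psi v)=e^\psi(\bar\partial\chi\otimes\sigma_0+\bar\partial\psi\otimes v).
\]
We have $|\bar\partial\psi|_\Omega^2\le\kappa$ and $|\bar\partial\chi|^2_\Omega\le c^{-1}|\bar\partial\chi|^2_\omega$. Theorem \ref{Dem}, applied to $he^{-\psi}$, gives
\[
\Big(\int_M|v|_h^2e^\psi\Big)^{\frac12}\le\Big(\frac1c\int_M|\bar\partial\chi|_\omega^2|\sigma_0|_h^2e^\psi\Big)^{\frac12}+\Big(\kappa\int_M|v|_h^2e^\psi\Big)^{\frac12}.
\]
The last term is finite and can be absorbed on the left.
\end{proof}

The dimension enters through the next lemma. It uses partial Bergman kernels as in \cite{Be,RW}. On a bounded domain, a similar role is played by B\l ocki's inequality \cite{Bl} for the $m$-th power of the pluricomplex Green function.

\begin{lemma}\label{well}
For each compact $E\subset M$ there is a constant $C$ with the following property. For every $\tau\ge1$ there is an $\omega_A$-psh function $\psi_\tau$ such that
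\[
-\tau\le\psi_\tau\le0,\qquad\psi_\tau=-\tau\ \text{ on }E,\qquad\mathrm{Vol}\{\psi_\tau<0\}\le C\tau^m .
\]
\end{lemma}

\begin{proof}
Let $\Hh_k=\Hh(h_A^k)$ and $B_k(x)=\sup\{|s(x)|^2:s\in\Hh_k,\ \|s\|\le1\}$. Equivalently, $B_k=\sum|s_l|^2$ for an orthonormal basis. The mean value inequality on balls of radius comparable to $1/k$ shows that $B_k=O(k^{2m})$ on compact sets. We also have
\begin{equation}\label{peak}
\liminf_{k\to\infty}k^{-m}B_k(x)\ge c_0\qquad\text{for all }x\in M,
\end{equation}
with $c_0=c_0(m,c_A)>0$. This follows from the peak section construction \cite{T}, which we recall. Choose coordinates centered at $x$ and a frame $e$ of $A$ with $|e|^2=\exp(-|z|^2+O(|z|^3))$. Let $s=\chi\,dz^1\wedge\dots\wedge dz^m\otimes e^k$, where $\chi$ has small support and equals one near $x$. Then $k^m\|s\|^2$ tends to a dimensional constant, and $|s(x)|^2\ge c(m)c_A^m$. The norm of $\bar\partial s$ is exponentially small in $k$, hence so is that of the solution of $\bar\partial v=\bar\partial s$ from Theorem \ref{Dem}. Since $v$ is holomorphic near $x$, we get $|v(x)|\to0$. The sections $s-v$ prove (\ref{peak}).

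Cover $E$ by finitely many coordinate balls $\{|z|<e^{-1}\}$, whose charts are defined near $\{|z|\le1\}$, and let $U$ be their union. By the bound on $B_k$ and the Schwarz lemma, there is $C_1>0$, independent of $k$ and $n$, such that
\[
|s|^2\le e^{C_1k-2n}\|s\|^2\quad\text{on }U
\]
whenever $s\in\Hh_k$ vanishes to order $n$ at all the centers. Let $\Hh_k'$ be the space of such sections for $n=\lceil(C_1+\tau)k/2\rceil$, and define $B_k'$ from $\Hh_k'$ as above. Counting Taylor coefficients, we obtain
\begin{equation}\label{codim}
B_k'\le e^{-k\tau}\ \text{ on }U,\qquad\int_M(B_k-B_k')=\mathrm{codim}\,\Hh_k'\le C_2(k\tau)^m .
\end{equation}
Let $\psi_\tau$ be the upper semicontinuous regularization of
\[
\limsup_{k\to\infty}\ \max\{k^{-1}\ln B_k',\,-\tau\}.
\]
On any relatively compact open set, the terms of this sequence are uniformly bounded, and they are $(\omega_A-\rho/k)$-psh for large $k$. Hence $\psi_\tau$ is $\omega_A$-psh. It takes values in $[-\tau,0]$ and equals $-\tau$ on $U$.

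Where $\psi_\tau<0$ we have $B_k'\to0$, so $\liminf k^{-m}(B_k-B_k')\ge c_0$ there. Fatou's lemma and (\ref{codim}) give $c_0\mathrm{Vol}\{\psi_\tau<0\}\le C_2\tau^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
The projections $\sigma$ of the sections $\chi\sigma_0$, with $\sigma_0\in\Hh(h)$ and $\chi\in C_0^\infty(M)$, are dense in $\Hh(h)$. We show that each of them has the stated integrability.

Take $\psi_\tau$ from Lemma \ref{well} with $E=\mathrm{supp}\,\chi$. Fix $0<\kappa<1$, let $N=2/\epsilon$, and set
\[
\psi=-\kappa\ln(N-\psi_\tau).
\]
Weights of this shape appear, for negative plurisubharmonic functions on domains, in \cite{BC,Ch}. The function $\psi$ is bounded and quasi-psh, and
\[
\ddb\psi=\frac{\kappa\,\ddb\psi_\tau}{N-\psi_\tau}+\kappa^{-1}i\partial\psi\wedge\bar\partial\psi\ge-\frac\epsilon2\omega_A+\kappa^{-1}i\partial\psi\wedge\bar\partial\psi .
\]
For nonsmooth $\psi_\tau$ the resulting inequality follows by local convolution, which converges in $W^{1,2}_{loc}$. So Lemma \ref{proj} applies with $c=\epsilon c_A/2$.

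On $E$ we have $e^\psi=(N+\tau)^{-\kappa}$. On $\{\psi_\tau=0\}$ we have $e^\psi=N^{-\kappa}$ and $\chi=0$. Therefore
\[
\int_{\{\psi_\tau=0\}}|\sigma|_h^2\le C\tau^{-\kappa},
\]
with $C$ independent of $\tau$. For $0<t\le1$ it follows that
\[
\mathrm{Vol}\{|\sigma|_h^2>t\}\le C\tau^m+Ct^{-1}\tau^{-\kappa}.
\]
The choice $\tau=t^{-1/(m+\kappa)}$ bounds this by $Ct^{-m/(m+\kappa)}$. Hence $|\sigma|_h^{2a}$ is integrable on $\{|\sigma|_h\le1\}$ when $a>\frac m{m+\kappa}$. On the complement it is at most $|\sigma|_h^2$. Since $\kappa<1$ is arbitrary, the theorem follows.
\end{proof}

\section{Integrable potentials on the universal cover}\label{S3}

Now let $X$ be admissible, with universal cover $M$ and deck group $\Gamma$. Functions and forms on $X$ are identified with their lifts. Theorems \ref{A} and \ref{B} will both be deduced from the following result.

\begin{theorem}\label{pot}
For every $\epsilon>0$ there is a quasi-psh function $\phi$ on $M$ such that $e^\phi$ is continuous and bounded, and
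\[
\ddb\phi\ge\frac m{m+1}\rho-\epsilon\,\omega,\qquad\int_Me^\phi<\infty .
\]
\end{theorem}

On $\mathbb{CH}^m$ an example is $\phi=t\ln(1-|z|^2)$ with $t$ slightly larger than $m$.

Let $r$ be the distance to a point $x_0\in M$. Let $D$ be an open ball centered at $x_0$ whose translates cover $M$. For a space $\mathcal V$ of holomorphic sections, $\overline{\mathcal V}$ denotes its closure under locally uniform convergence.

\begin{lemma}\label{runge}
Let $h_0,h_1$ be singular metrics on a line bundle over $M$, both with curvature at least $c\,\omega$, where $c>0$. If $h_1\le e^{C(1+r)}h_0$ for some $C$, then $\Hh(h_0)\subset\overline{\Hh(h_1)}$.
\end{lemma}

\begin{proof}
Using a $\Gamma$-equivariant partition of unity, choose a smooth $\tilde r\ge0$ such that $\tilde r-r$, $\nabla\tilde r$ and $\nabla^2\tilde r$ are bounded. The bounded functions $\psi_n=\delta n(1-e^{-\tilde r/n})$ increase to $\delta\tilde r$. Their gradients and Hessians are $O(\delta)$, uniformly in $n\ge1$. Fix $\delta>0$ so small that
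\[
c\,\omega+\ddb\psi_n\ge2i\partial\psi_n\wedge\bar\partial\psi_n+\tfrac c2\,\omega\qquad\text{for all }n.
\]
Apply Lemma \ref{proj} to $h_t=h_0^{1-t}h_1^t$ and $\psi_n$, and let $n\to\infty$. It shows that the sections with $\int_M|\sigma|_{h_t}^2e^{\delta r}<\infty$ are dense in $\Hh(h_t)$, for every $t\in[0,1]$.

For $0\le t\le t'\le1$ we have $h_{t'}\le e^{C(t'-t)(1+r)}h_t$. Hence $\Hh(h_t)\subset\overline{\Hh(h_{t'})}$ whenever $C(t'-t)\le\delta$. Finitely many such steps lead from $t=0$ to $t=1$.
\end{proof}

By (i) there is a $(-\rho)$-psh function $\Phi\le0$ on $X$. By (ii) there is a Hermitian line bundle $A$ on $M$ whose curvature $\omega_A$ is a $\Gamma$-invariant K\"ahler form. For $j\ge0$ let
\[
L_j=K^j\otimes A,
\]
and write $|\cdot|$ for its smooth metric, which has curvature $\omega_A-j\rho$. The singular metric $h^{(j)}=|\cdot|^2e^{-j\Phi}$ has curvature at least $\omega_A$. Elements of $\Hh(h^{(j)})$ are sections of $L_{j+1}$. The next lemma is standard, cf.\ \cite{D2,S}.

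\begin{lemma}\label{OT}
After replacing $A$ by a fixed power, the following holds for all $j\ge0$. If $x\in\overline D$ and $\Phi(x)>-\infty$, there is $\sigma\in\Hh(h^{(j)})$ with $|\sigma(x)|^2=e^{j\Phi(x)}$ and $\|\sigma\|\le C$, where $C$ does not depend on $x$.
\end{lemma}

\begin{proof}
By compactness we may choose, uniformly for $x\in\overline D$, a coordinate ball $\{|z|<1\}$ centered at $x$ and a cut-off function $\chi\ge0$ supported in it, with $\chi=1$ on $\{|z|<\frac12\}$. Put $\Psi=2m\chi\ln|z|\le0$. Replace $A$ by a power such that $\omega_A+\ddb\Psi\ge\omega$ for all these $x$.

The local weight of $h^{(j)}$ is plurisubharmonic. By the Ohsawa--Takegoshi theorem \cite{OT} there is a holomorphic section $s$ on the ball with $|s(x)|^2_{h^{(j)}}=1$ and $\int|s|^2_{h^{(j)}}\le C$. Solve $\bar\partial v=\bar\partial\chi\otimes s$ by Theorem \ref{Dem}, with the metric $h^{(j)}e^{-\Psi}$. The solution is holomorphic near $x$, where $e^{-\Psi}$ is not integrable. So $v(x)=0$, and we take $\sigma=\chi s-v$.
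\end{proof}

\begin{proposition}\label{ind}
For every $j\ge1$ and $a\in(\frac m{m+1},1)$ there is an $(\omega_A-j\rho)$-psh function $\phi_j$ on $M$ such that $e^{\phi_j}$ is continuous and bounded, and
\[
\phi_j\ge j\Phi-C(1+r)\ \text{ for some }C,\qquad\int_Me^{a\phi_j/j}<\infty .
\]
\end{proposition}

\begin{proof}
Let $j\ge0$. If $j\geq 1$, assume the assertion for $j$ and all exponents. Given $a$, we construct $\phi_{j+1}$. Put $b=a/(j+1)$, and let $\mathcal V$ be the vector space of holomorphic sections of $L_{j+1}$ with $\int_M|\sigma|^{2b}<\infty$. We first claim that
\begin{equation}\label{dense}
\Hh(h^{(j)})\subset\overline{\mathcal V}.
\end{equation}
For $j=0$ this is Theorem \ref{Lp}. For $j\ge1$ choose $t<1$ with $ta>\frac m{m+1}$, and take $\phi_j$ for the exponent $ta$. On $L_j$ consider the metric
\[
h=|\cdot|^2e^{-\phi},\qquad\phi=t\phi_j+(1-t)j\Phi .
\]
It satisfies
\[
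\Theta(h)\ge(1-t)\omega_A,\qquad h\le e^{C(1+r)}h^{(j)},\qquad\int_Me^{a\phi/j}\le\int_Me^{ta\phi_j/j}<\infty .
\]
Lemma \ref{runge} gives $\Hh(h^{(j)})\subset\overline{\Hh(h)}$. By H\"older's inequality,
\[
\int_M|\sigma|^{2b}\le\Big(\int_M|\sigma|_h^{2a}\Big)^{\frac1{j+1}}\Big(\int_Me^{a\phi/j}\Big)^{\frac j{j+1}}.
\]
Thus $\Hh(h)\subset\overline{\mathcal V}$ by Theorem \ref{Lp}, and (\ref{dense}) follows.

We now use standard facts on coherent sheaves \cite{GR}. By the strong Noetherian property, $\mathcal V$ generates a coherent subsheaf $\mathcal J\subset\mathcal O(L_{j+1})$, and finitely many $\sigma_1,\dots,\sigma_n\in\mathcal V$ generate it near $\overline D$. Sections of a coherent subsheaf are closed under locally uniform limits. By (\ref{dense}), every $\sigma\in\Hh(h^{(j)})$ is therefore a section of $\mathcal J$.

Let $U$ be a small coordinate ball centered at a point of $\overline D$. The map $\mathcal O(U)^n\to\mathcal J(U)$ given by $(f_l)\mapsto\sum f_l\sigma_l$ is onto by Cartan's Theorem B, hence open. So for $U'\Subset U$ we can write $\sigma=\sum f_l\sigma_l$ with $\sup_{U'}|f_l|\le C\|\sigma\|$. Covering $\overline D$ by finitely many $U'$ and using Lemma \ref{OT}, we find $c>0$ such that
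\begin{equation}\label{lower}
F:=\sum_{l=1}^n|\sigma_l|^2\ge c\,e^{j\Phi}\ge c\,e^{(j+1)\Phi}\quad\text{on }\overline D .
\end{equation}

The function $\ln F$ is $\alpha$-psh for the $\Gamma$-invariant form $\alpha=\omega_A-(j+1)\rho$. Since $F^b$ is integrable, the mean value inequality shows that $F$ is bounded. The orbit of $x_0$ grows at most exponentially, so $\sum_\gamma e^{-b\Lambda r(\gamma x_0)}<\infty$ for some $\Lambda>0$. Define
\[
e^{\phi_{j+1}}=\sum_{\gamma\in\Gamma}e^{-\Lambda r(\gamma x_0)}\,F\circ\gamma^{-1}.
\]
The series converges uniformly, and the logarithms of its partial sums are $\alpha$-psh. Hence $e^{\phi_{j+1}}$ is continuous and bounded, and $\phi_{j+1}$ is $\alpha$-psh. On $\gamma D$, the term indexed by $\gamma$ and (\ref{lower}) give $\phi_{j+1}\ge(j+1)\Phi-C(1+r)$. Finally, since $b<1$,
\[
\int_Me^{b\phi_{j+1}}\le\sum_\gamma e^{-b\Lambda r(\gamma x_0)}\int_MF^b<\infty .\qedhere
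\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
The function $\phi=a\phi_j/j$ satisfies $\ddb\phi\ge a\rho-\frac aj\omega_A$. Take $a$ close to $\frac m{m+1}$ and $j$ large.
\end{proof}

\section{Spectrum and gradient estimate}\label{S4}

The following lemma converts an integrable potential into a test function. The measure $\mu$ records the loss in the estimate and will be needed for rigidity.

\begin{lemma}\label{test}
Let $\phi$ be quasi-psh on a complete K\"ahler manifold $M$. Suppose that $e^\phi\in L^1(M)$ and $\Delta\phi\ge-\theta$ for a constant $\theta\ge0$. Then $w=e^{\phi/2}$ lies in $W^{1,2}(M)$, and
\[
\mu=\Delta(w^2)-4|\nabla w|^2+\theta w^2
\]
is a nonnegative measure of total mass $\theta\int_Mw^2-4\int_M|\nabla w|^2$. In particular, $4\lambda_1(M)\le\theta$.
\end{lemma}

\begin{proof}
The function $\phi_N=\max\{\phi,-N\}$ is locally bounded, lies in $W^{1,2}_{loc}$, and satisfies $\Delta\phi_N\ge-\theta$. Test this inequality with $\zeta e^{\phi_N}$, where $\zeta\ge0$ is Lipschitz with compact support. For $w_N=e^{\phi_N/2}$ we obtain
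\begin{equation}\label{wN}
4\int_M\zeta|\nabla w_N|^2+2\int_Mw_N\langle\nabla w_N,\nabla\zeta\rangle\le\theta\int_M\zeta w_N^2 .
\end{equation}
With $\zeta=\chi^2$ this gives $2\int\chi^2|\nabla w_N|^2\le\int(\theta\chi^2+2|\nabla\chi|^2)w_N^2$. Letting $N\to\infty$ and using completeness, we get $w\in W^{1,2}(M)$. Then (\ref{wN}) passes to the limit and says that $\mu\ge0$. The total mass is found by letting $\zeta$ increase to one with $\sup|\nabla\zeta|\to0$.
\end{proof}

\begin{proof}[Proof of inequality (\ref{main})]
Let $H$ be the harmonic $(1,1)$-form on $X$ cohomologous to $-\frac m{m+1}\rho$. Its trace is constant, so
\[
2\,\mathrm{tr}\,H=\theta_0:=-\frac m{m+1}\overline S .
\]
Condition (i) gives $\theta_0\ge0$. Write $-\frac m{m+1}\rho=H+\ddb v$ with $v\in C^\infty(X)$, and add $v$ to the function from Theorem \ref{pot}. For each $\epsilon>0$ we obtain $\phi$, with $e^\phi$ continuous and bounded, such that
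\begin{equation}\label{phi}
\ddb\phi\ge-H-\epsilon\,\omega,\qquad\Delta\phi\ge-\theta_0-2m\epsilon,\qquad\int_Me^\phi<\infty .
\end{equation}
Lemma \ref{test} gives $4\lambda_1(M)\le\theta_0+2m\epsilon$, and we let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
In all three cases $\omega=d\eta$ for a real form $\eta$. For $t>0$, the connection $d-it\eta$ makes the trivial Hermitian line bundle into a holomorphic line bundle $A_t$ of curvature $t\omega$. Let $\Hh_t$ be the space of $L^2$ holomorphic sections of $K\otimes A_t$. We claim that $\Hh_t\ne0$ for all $t>0$.

In case (a), let $\ell(t)$ be the infimum of $\|\bar\partial_ts\|/\|s\|$ over nonzero smooth sections with compact support. Since $\bar\partial_t=\bar\partial-it\eta^{0,1}$ and $\eta$ is bounded, $\ell$ is continuous. If $\Hh_t\ne0$, then cutting off a holomorphic section shows that $\ell(t)=0$. If $\Hh_t=0$, then $\ell(t)\ge\sqrt t$ by Theorem \ref{Dem}. The first alternative holds for large integers by (\ref{peak}), and so for all $t>0$ by continuity.

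In the other two cases it is enough to find $\Psi$, bounded above and smooth away from a point $x_0$, with $\ddb\Psi\ge-\frac t2\omega$ and $e^{-\Psi}$ not integrable near $x_0$. The argument of Lemma \ref{OT} then produces a section in $\Hh_t$ that is nonzero at $x_0$. In case (b) take $\Psi=2m\ln|z-x_0|$. In case (c) let $r$ be the distance to $x_0$. Hessian comparison gives $\nabla^2\ln r\ge r^{-2}(g-2dr\otimes dr)$, so $\ln r$ is plurisubharmonic. Take $\Psi=2m\,\zeta(\ln(r/R))$, where $\zeta$ is smooth and nondecreasing, $\zeta(s)=s$ for $s\le0$, and $\zeta$ is constant for $s\ge1$. Then $\ddb\Psi\ge-CR^{-2}\omega$, and we choose $R$ large. This proves the claim.

By Theorem \ref{Lp} there is a nonzero $\sigma\in\Hh_t$ with $|\sigma|^{2a}\in L^1(M)$ for all $a\in(\frac m{m+1},1]$. Since $\Delta\ln|\sigma|^2\ge S-2mt$, Lemma \ref{test} gives
\[
4\lambda_1(M)\le a\big(4m(m+1)+2mt\big).
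\]
Now let $a\to\frac m{m+1}$ and $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Constants below do not depend on $u$. Put $Q=|\nabla\ln u|^2=-\Delta\ln u$. Yau's estimate gives $Q\le C$. Let $P_t$ be the heat semigroup of $M$ and $p_t$ its kernel. The Harnack inequality of \cite{LY} gives
\begin{equation}\label{LY}
p_t(x,y)\le Cp_{t+1}(z,y)\qquad\text{for }x,z\in D,\ y\in M,\ t\ge1 .
\end{equation}

Take $\phi$ as in (\ref{phi}), normalized by $\phi\le0$, and let $\theta=\theta_0+2m\epsilon$. Since $M$ is stochastically complete, the maximum principle applied to $\max\{\phi,-N\}$ gives $P_t\phi\ge\phi-\theta t$. Choose $z\in D$ with $\phi(z)>-\infty$. By (\ref{LY}) we have $P_1\phi\ge CP_2\phi(z)>-\infty$ on $D$. Hence $P_t\phi\ge-\theta t-C$ on $D$ for $t\ge1$. Jensen's inequality now yields
\begin{equation}\label{ent}
-\int_Mp_t(x,y)\ln p_t(x,y)\,dy\le\ln\int_Me^\phi-P_t\phi(x)\le\theta t+C,\qquad x\in D .
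\end{equation}
On the other hand, (\ref{LY}) and the bound on $Q$ imply
\[
u(y)\ge\int_Dp_{t+1}(z,y)u(z)\,dz\ge c\,u(x)p_t(x,y).
\]
Combining this with (\ref{ent}), we get
\[
\int_0^tP_sQ(x)\,ds=\int_Mp_t(x,y)\ln\frac{u(x)}{u(y)}\,dy\le\theta t+C .
\]
This holds for all $x\in M$, because we may replace $u$ by $u\circ\gamma$.

Fix $t\geq 1$ with $C/t\le\epsilon$ and put $v=t^{-1}\int_0^t(t-s)P_sQ\,ds$. Then
\begin{equation}\label{cob}
Q+\Delta v=\frac1t\int_0^tP_sQ\,ds\le\theta+\epsilon .
\end{equation}
Both $v$ and $\Delta v$ are bounded independently of $u$, and hence so is $\nabla v$ by interior estimates. Since $u$ is harmonic,
\begin{equation}\label{parts}
\Big|\int_Mu\chi^2\Delta v\Big|=\Big|\int_M\langle\nabla\chi^2,\,v\nabla u-u\nabla v\rangle\Big|\le C\int_Mu|\chi||\nabla\chi| .
\end{equation}
Multiply (\ref{cob}) by $u\chi^2$ and integrate. By (\ref{parts}) and Young's inequality we obtain the theorem, with $(2m+2)\epsilon$ in place of $\epsilon$.
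\end{proof}

Inequality (\ref{ent}) also shows that the Kaimanovich entropy \cite{K} of $(X,g)$ is at most $-\frac m{m+1}\overline S$. Under the Ricci bound, the estimate $4m^2$ was proved in \cite{M2}.

To see that exponents $p>2$ must be excluded, let $m=1$ and $g=e^{2f}g_0$. Here $g_0$ has curvature $-4$, the function $f$ is nonconstant, and the two metrics have equal area, so that $\overline S=-8$. On the upper half plane, $u=y$ has $Q=4e^{-2f}$. This is a nonconstant function on $X$ with mean $4$. Hence $Q^{p/2}=q+\Delta v$ on $X$ for some $v$ and a constant $q>2^p$. Fix $0\neq\zeta\in C_0^\infty(-1,1)$ and let $\chi_n=\zeta(n^{-1}\ln y)\zeta(e^{-2n}x)$. Then $\int u|\nabla\chi_n|^2=o(\int u\chi_n^2)$, and (\ref{parts}) shows that $\int uQ^{p/2}\chi_n^2/\int u\chi_n^2\to q$. So (\ref{MW}) fails for small $\epsilon$.

\section{Rigidity in the equality case}\label{S5}

Equality holds in (\ref{main}) for $\mathbb{CH}^m$. Since $\overline S\le0$, after scaling the rest of Theorem \ref{A} is the following statement.

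\begin{theorem}\label{R}
Let $X$ be admissible, and let $g$ be a K\"ahler metric with $\overline S=-4m(m+1)$ and $\lambda_1(M)=m^2$. Then $M$ is holomorphically isometric to $\mathbb{CH}^m$.
\end{theorem}

The mass of our test functions may spread out as $\epsilon\to0$. We therefore recenter them by all deck transformations at once and take a limit of measures, in the spirit of Ledrappier and X.~Wang \cite{LeW}. Recentering is also used in \cite{BeC}. Recall that now $2\,\mathrm{tr}\,H=4m^2$.

\begin{proposition}\label{limit}
Under the assumptions of Theorem \ref{R}, there is a probability measure $\nu$ whose support $\mathcal Z$ is a compact subset of $C^\infty(M)$, such that every $f\in\mathcal Z$ satisfies
\begin{equation}\label{Z}
\ddb f=H,\qquad|\nabla f|^2=\Delta f=4m^2,
\end{equation}
and such that $U(x)=\int_{\mathcal Z}e^{-f(x)}d\nu(f)$ is constant on $D$.
\end{proposition}

\begin{proof}
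Take $\phi_n$ as in (\ref{phi}) with $\epsilon=\epsilon_n\to0$. Let $w_n$ and $\mu_n$ be given by Lemma \ref{test} with $\theta=4m^2+2m\epsilon_n$. Add a constant to $\phi_n$ so that the positive numbers $c_{n,\gamma}=\int_{\gamma D}w_n^2$ satisfy $\sum_\gamma c_{n,\gamma}=1$. Then $\int_Mw_n^2\le1$.

The quadratic form $\mathcal E(w)=\int_M(|\nabla w|^2-m^2w^2)$ is nonnegative, and
\[
\mu_n(M)+4\mathcal E(w_n)=2m\epsilon_n\int_Mw_n^2\to0 .
\]
By the Cauchy--Schwarz inequality, $|\mathcal E(w_n,\zeta)|\le\mathcal E(w_n)^{1/2}\|\nabla\zeta\|_{L^2}$ for $\zeta\in C_0^\infty(M)$. The Riesz representation theorem gives vector fields $Y_n$ with
\[
\Delta w_n+m^2w_n=\mathrm{div}\,Y_n,\qquad\int_M|Y_n|^2\to0 .
\]
Define
\[
w_{n,\gamma}=c_{n,\gamma}^{-1/2}\,w_n\circ\gamma,\qquad Y_{n,\gamma}=c_{n,\gamma}^{-1/2}\gamma^*Y_n,\qquad\mu_{n,\gamma}=c_{n,\gamma}^{-1}\gamma^*\mu_n .
\]
The translates of any ball $B$ have bounded overlap. Therefore
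\begin{align}
\sum_\gamma c_{n,\gamma}\|w_{n,\gamma}\|^2_{W^{1,2}(B)}&\le C(B),\label{tight}\\
\sum_\gamma c_{n,\gamma}\Big(\|Y_{n,\gamma}\|^2_{L^2(B)}+\mu_{n,\gamma}(B)\Big)&\to0.\label{small}
\end{align}
Consider the probability measures $\nu_n=\sum_\gamma c_{n,\gamma}\delta_{w_{n,\gamma}}$ on the Polish space
\[
\mathcal Y=\Big\{w\in L^2_{loc}(M):w\ge0,\ \int_Dw^2=1\Big\}.
\]
They are tight by (\ref{tight}), Chebyshev's inequality and Rellich's theorem. After passing to a subsequence, they converge weakly to a probability measure $\nu$.

Let $w\in\mathrm{supp}\,\nu$. Each neighborhood of $w$ has $\nu_n$-measure bounded away from zero for large $n$. By (\ref{small}) and a diagonal argument, we find $n_l\to\infty$ and $\gamma_l\in\Gamma$ such that $v_l=w_{n_l,\gamma_l}\to w$ in $L^2_{loc}$, while $Y_{n_l,\gamma_l}\to0$ in $L^2_{loc}$ and $\mu_{n_l,\gamma_l}(B)\to0$ for every ball $B$.

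It follows that $\Delta w=-m^2w$, so $w$ is smooth and positive. Caccioppoli's inequality for the equation
\[
(\Delta+m^2)(v_l-w)=\mathrm{div}\,Y_{n_l,\gamma_l}
\]
shows that $v_l\to w$ in $W^{1,2}_{loc}$. We can thus pass to the limit in the definition of $\mu_{n_l,\gamma_l}$, and obtain
\[
0=\Delta(w^2)-4|\nabla w|^2+4m^2w^2=2m^2w^2-2|\nabla w|^2 .
\]
Hence $f=-\ln w^2$ satisfies $|\nabla f|^2=\Delta f=4m^2$, and $e^{-f}$ is harmonic.

The functions $\ln v_l^2$ are $(H+\epsilon_{n_l}\omega)$-psh, and they are locally uniformly bounded above by the mean value inequality. A subsequence converges to $-f$ almost everywhere, hence in $L^1_{loc}$ by compactness of plurisubharmonic functions. So $H-\ddb f\ge0$. This form has trace zero and therefore vanishes, which proves (\ref{Z}).

We now regard $\nu$ as a measure on the functions $f$. Its support is compact in $C^\infty(M)$ by (\ref{Z}), the normalization $\int_De^{-f}=1$ and elliptic estimates. In particular, $U$ is positive and harmonic.

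For $\zeta\in C_0^\infty(D)$, the functional $w\mapsto\int\zeta w^2$ is bounded and continuous on $\mathcal Y$. So on $D$ the function $U$ is the distributional limit of
\[
\int_{\mathcal Y}w^2\,d\nu_n=\sum_\gamma w_n^2\circ\gamma .
\]
These functions are $\Gamma$-invariant, and $D$ projects onto $X$. Therefore $U|_D$ is the lift of a harmonic function on $X$, which is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{R}]
We work in a unitary frame, normalized as in \cite{MW} by $\Delta f=4f_{\alpha\bar\alpha}$ and $|\nabla f|^2=4f_\alpha f_{\bar\alpha}$, with summation over repeated indices. The forms $\ddb f$, $H$ and $\rho$ have components $f_{\alpha\bar\beta}$, $H_{\alpha\bar\beta}$ and $R_{\alpha\bar\beta}$. For $f\in\mathcal Z$, equation (\ref{Z}) reads
\[
f_{\alpha\bar\beta}=H_{\alpha\bar\beta},\qquad f_\alpha f_{\bar\alpha}=H_{\alpha\bar\alpha}=m^2 .
\]
For $x\in D$, let $\mathbb E_x$ denote the average over $\mathcal Z$ with respect to the probability measure $U^{-1}e^{-f(x)}d\nu(f)$. The equation $U_{\alpha\bar\beta}=0$ says that
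\begin{equation}\label{cov}
\mathbb E_x[f_\alpha f_{\bar\beta}]=H_{\alpha\bar\beta}(x).
\end{equation}

As in \cite{M1,MW}, we treat the two parts of the Hessian separately. Differentiating the constant $f_\alpha f_{\bar\alpha}$ once, and then applying the Bochner formula to it, gives
\[
f_{\alpha\beta}f_{\bar\alpha}f_{\bar\beta}=-H_{\alpha\bar\beta}f_{\bar\alpha}f_\beta,\qquad
|f_{\alpha\beta}|^2+|H_{\alpha\bar\beta}|^2+R_{\alpha\bar\beta}f_{\bar\alpha}f_\beta=0 .
\]
Consequently,
\[
\Big|f_{\alpha\beta}+\frac1mf_\alpha f_\beta\Big|^2=m^2-|H_{\alpha\bar\beta}|^2-\Big(R_{\alpha\bar\beta}+\frac2mH_{\alpha\bar\beta}\Big)f_{\bar\alpha}f_\beta .
\]
Averaging with (\ref{cov}), we obtain
\begin{equation}\label{avg}
\mathbb E_x\Big|f_{\alpha\beta}+\frac1mf_\alpha f_\beta\Big|^2=m^2-\frac{m+2}m|H_{\alpha\bar\beta}|^2-R_{\alpha\bar\beta}H_{\beta\bar\alpha}.
\end{equation}
The right side is a function on $X$, and (\ref{avg}) shows that it is nonnegative. The form $\rho+\frac{m+1}mH$ is exact, so it is $L^2$-orthogonal to the harmonic form $H$. The integral of the right side over $X$ is therefore
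\[
\int_X\Big(m^2-\frac1m|H_{\alpha\bar\beta}|^2\Big)=-\frac1m\int_X|H_{\alpha\bar\beta}-mg_{\alpha\bar\beta}|^2\le0 .
\]
Hence $H_{\alpha\bar\beta}=mg_{\alpha\bar\beta}$, and both sides of (\ref{avg}) vanish. So every $f\in\mathcal Z$ satisfies
\[
f_{\alpha\bar\beta}=mg_{\alpha\bar\beta},\qquad f_{\alpha\beta}=-\frac1mf_\alpha f_\beta\qquad\text{on }D .
\]
Differentiating once more and using the Ricci identity, we find
\[
R_{\alpha\bar\delta\beta\bar\gamma}f_\delta=f_{\alpha\beta\bar\gamma}-f_{\alpha\bar\gamma\beta}=-\big(g_{\alpha\bar\gamma}g_{\beta\bar\delta}+g_{\beta\bar\gamma}g_{\alpha\bar\delta}\big)f_\delta .
\]
Since $H$ is positive definite, (\ref{cov}) shows that the covectors $\partial f(x)$, $f\in\mathcal Z$, span the holomorphic cotangent space at each $x\in D$. Thus
\[
R_{\alpha\bar\delta\beta\bar\gamma}=-\big(g_{\alpha\bar\gamma}g_{\beta\bar\delta}+g_{\beta\bar\gamma}g_{\alpha\bar\delta}\big)
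\]
on $D$, and hence on $M$. This is the curvature tensor of $\mathbb{CH}^m$. As $M$ is complete and simply connected, the theorem follows.
\end{proof}

\end{document}
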